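\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\Z{\mathbb{Z}} \def\R{\mathbb{R}} \def\N{\mathbb{N}} \def\F{\mathbb{F}}
\def\St{\mathcal{S}} \def\G{\Gamma} \def\a{\alpha} \def\b{\beta}
\def\ol{\overline} \def\wti{\widetilde} \def\what{\widehat}
\def\Hom{\operatorname{Hom}}
\newcommand{\cyc}[1]{\langle #1\rangle}
\newcommand{\ccyc}[1]{\overline{\langle #1\rangle}}

\begin{document}
\title{Rigidity of the virtual Thurston norm of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Thurston seminorms of the finite covers of a 3-manifold combine to a seminorm on a single real vector space. We prove that two hyperbolic 3-manifolds are commensurable if and only if these spaces are isometric, and we determine all the isometries. For an aspherical 3-manifold with empty or toroidal boundary, the space determines the hyperbolic JSJ-components up to commensurability.
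\end{abstract}

\keywords{3-manifolds, Thurston norm, fibered cones, commensurability}
\maketitle

%===================================================
\section{Introduction}

Let $N$ be a compact, connected, orientable and aspherical 3-manifold whose boundary is a possibly empty union of tori, and write $G=\pi_1(N)$. The Thurston seminorm $x_N$ on $H^1(N;\R)$ measures the minimal complexity of a surface dual to a given class \cite{Th86}. Pulling a class back to a finite cover multiplies its seminorm by the degree \cite[Corollary~6.13]{Ga83}. We therefore obtain a seminorm
\[ \|\phi\|:=\frac{x_{N'}(\phi)}{[G:G']}\qquad\text{on}\qquad V(N):=\varinjlim H^1(N';\R)=\varinjlim \Hom(G',\R),\]
where $G'=\pi_1(N')$ runs through the finite-index subgroups of $G$. We call it the \emph{virtual Thurston seminorm}. A finite cover of $N$ gives the same space with a rescaled seminorm, so the isometry type of $V(N)$ depends only on the commensurability class of $N$.

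Boileau and Friedl \cite{BF19} investigated how much of the geometry of $N$ is visible in the Thurston seminorms of its finite covers. Using the dimensions of the kernels and the way the covers lie over each other, they decided whether $N$ is hyperbolic, mixed or a graph manifold. We show that for hyperbolic manifolds the normed space $V(N)$ is a complete commensurability invariant. The precise statement uses the following notions.
\begin{enumerate}
\item A class in $H^1(N';\R)$ is \emph{fibered} if it lies in a \emph{fibered cone}, that is, in the open cone over a fibered face of the unit ball of $x_{N'}$. This property depends only on the image of the class in $V(N)$.
\item If $\phi\in V(N)$ is fibered, its \emph{virtual fibered cone} $C_\phi\subset V(N)$ is the union, over all covers on which $\phi$ is defined, of the closures of the fibered cones containing $\phi$.
\item The profinite completion $\what{G}$ acts on $V(N)$ through the deck groups of the regular covers. An isomorphism $\theta$ between finite-index subgroups of $\pi_1(M)$ and $G$ induces an isomorphism $\theta_*\colon V(M)\to V(N)$. The maps $y\circ\theta_*$ with $y\in\what{G}$ are called \emph{geometric}.
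\end{enumerate}

\begin{theorem}\label{mainthm}
Let $M$ and $N$ be hyperbolic $3$-manifolds, closed or with cusps. For a linear isomorphism $T\colon V(M)\to V(N)$ the following are equivalent.
\begin{enumerate}
\item $T$ multiplies the virtual Thurston norm by a constant.
\item $T$ maps the set of fibered classes onto the set of fibered classes.
\item $T$ maps some virtual fibered cone onto a virtual fibered cone.
\item $T$ is a real multiple of a geometric map.
\end{enumerate}
\end{theorem}

We stress that $T$ is only a map of vector spaces. It is not assumed to respect the subspaces $H^1(N';\R)$, their integral lattices, the degrees of the covers or the deck groups. In this sense the theorem is an analogue of Royden's theorem \cite{Ro71} that a closed Riemann surface of genus at least two is determined by its normed space of quadratic differentials.

\begin{corollary}\label{maincor}
Let $M$ be a hyperbolic $3$-manifold and let $N$ be any $3$-manifold as above. Then $V(M)$ and $V(N)$ are linearly isometric if and only if $M$ and $N$ have homeomorphic finite covers.
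\end{corollary}

Some hypothesis on $M$ is needed, since all Sol-manifolds give a line with the zero seminorm. In general we recover the hyperbolic part of the JSJ-decomposition, which refines the trichotomy of \cite{BF19}.

\begin{theorem}\label{mainthm2}
Let $M$ and $N$ be $3$-manifolds as above. If $V(M)$ and $V(N)$ are linearly isometric, then the hyperbolic JSJ-components of $M$ and those of $N$ represent the same set of commensurability classes.
\end{theorem}

The closest earlier results start from an isomorphism between the profinite completions of the fundamental groups. Following work of Boileau--Friedl \cite{BF20}, Liu \cite{Li23} showed that for hyperbolic manifolds such an isomorphism identifies the Thurston norms of corresponding finite covers, and that it determines the manifold up to finitely many possibilities. Recently Xu \cite{Xu26} proved that lattices in $\operatorname{PSL}(2,\mathbb{C})$ are distinguished from each other by their profinite completions; see also Hou \cite{Ho26}. By Liu's theorem, a profinite isomorphism gives an isometry $T$ that intertwines the actions of the two profinite groups. Theorem~\ref{mainthm} requires no group action. We do not use \cite{Xu26,Ho26}, and in Corollary~\ref{cor:xu} we recover the manifold case of Xu's theorem from the equivariant case of our argument.

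Here is an outline of the proof. By Fried's work, $C_\phi$ is dual to the periodic orbits of a flow on the inverse limit of the finite covers. In Section~\ref{sec:sep} we construct classes in $C_\phi$ that vanish on two given orbits and only on orbits near them. In Section~\ref{sec:det} we deduce that the convex geometry of $C_\phi$ recognizes the periodic orbits, and that it coarsely recognizes when two of them meet. In Section~\ref{sec:comm} we rebuild the fundamental group from this incidence relation.

The description of faces of $C_\phi$ by subgraphs of a transition graph, and the use of finite covers to produce extreme rays, go back to Liu \cite{Li20,Li23}. Matching periodic orbits is also a step in \cite{Ho26}. Ordered cohomology was used as an invariant of flows by Boyle--Handelman \cite{BH96}. The passage from a locally constant cocycle to a homomorphism is familiar from the orbit equivalence theory of odometers \cite{CM16}.

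\subsection*{Convention.} All 3-manifolds are as in the first sentence of the paper, and hyperbolic manifolds have finite volume. A \emph{piece} is a component of the manifold cut along its JSJ-tori, so a hyperbolic manifold is its own only piece. A bar denotes closure in a profinite group or in an inverse limit. A \emph{directed cycle} is a closed directed edge path of positive length, not necessarily embedded.

%===================================================
\section{The description of virtual fibered cones}\label{sec:cones}

In Sections~\ref{sec:cones}--\ref{sec:det} we assume that $N$ is not a graph manifold, and we write $G=\pi_1(N)$ and $V=V(N)$. The goal of this section is to describe a virtual fibered cone by one finite graph. We use the following known facts.
\begin{enumerate}
\item[(A)] Each fibered cone is the interior of a polyhedral cone $\{x_N=e\}$, where $e\leq x_N$ is a rational linear form \cite{Th86}. Every class in $V$ lies in the closure of a fibered cone of some finite cover \cite{Ag08,Ag13,PW18,Wi21}.
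\item[(B)] A class is fibered if and only if its restriction to every piece is fibered \cite[Theorem~4.2]{EN85}.
\item[(C)] A finitely generated subgroup of a hyperbolic 3-manifold group is geometrically finite or a virtual fiber group. This follows from the tameness and covering theorems, see \cite[Chapter~4]{AFW15}. So if the subgroup lies in the kernel of a non-zero non-fibered integral class, then it is geometrically finite.
\item[(D)] Let $\G\subset G$ be the group of a hyperbolic piece. Its closure in $\what{G}$ is $\what{\G}$, see \cite[Theorem~A]{WZ10} and \cite[Section~3]{BF19}. For finitely generated $K,L\subset\G$ we have $\ol{K}\,\ol{L}\cap\G=KL$ by \cite[Theorem~2.2]{MM22} and $\ol{K}\cap\ol{L}=\ol{K\cap L}$ by \cite[Corollary~1.2]{Mi22}. In particular $K$ is dense only if $K=\G$. Moreover, if $K\cap L=1$ and $g,g'\in\G$, then $\ol{K}g\cap\ol{L}g'$ is empty or a single element of $\G$.
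\item[(E)] The groups $\what{\Z}$ and $\what{\Z}/\Z$ are torsion-free. Hence, if some integral class is non-zero on $c\in G$, then $\a\mapsto c^\a$ is a homeomorphism $\what{\Z}\to\ccyc{c}$, and $c^\a\in G$ only for $\a\in\Z$.
\end{enumerate}
We also use that commutation is transitive on the non-trivial elements of $\G$, and that non-commuting elements $a,b\in\G$ have no common fixed point at infinity. For such elements and large $n$, the product $a^nb^n$ maps a closed disk into its interior. So it is loxodromic, and it commutes with neither $a$ nor $b$.

\begin{lemma}\label{lem:smooth}
A class $\phi\in V$ is fibered if and only if $t\mapsto\|\phi+t\eta\|$ is differentiable at $0$ for every $\eta\in V$. In this case
\begin{align*}
C_\phi&=\{\eta\mid \|\phi+\eta\|=\|\phi\|+\|\eta\|\}\\
&=\{\eta\mid \phi+t\eta\text{ is fibered for all }t\geq0\}.
\end{align*}
\end{lemma}

\begin{proof}
The seminorms are polyhedral. So the differentiability condition says that $x_{N'}$ is linear near $\phi$ for every $N'$ on which $\phi$ is defined. This holds for fibered classes. Conversely, by (A) we can choose $N'$ such that $\phi$ lies in the closure $\{x_{N'}=e\}$ of a fibered cone. If $x_{N'}$ is linear near $\phi$, then it equals $e$ near $\phi$, and $\phi$ is fibered.

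The equality $\|\phi+\eta\|=\|\phi\|+\|\eta\|$ says that $x_{N'}$ is affine on the segment from $\phi$ to $\eta$. For fibered $\phi$ this means $x_{N'}(\eta)=e(\eta)$. The second description holds because the fibered cones are open, convex and disjoint.
\end{proof}

Let $\phi\in V$ be fibered. We call $(N,\phi)$ \emph{prepared} if
\begin{enumerate}
\item $\phi$ lies in $H^1(N;\R)$,
\item each Seifert fibered piece is a product $S^1\times\Sigma$ with $\chi(\Sigma)<0$, and
\item for each hyperbolic piece $P$, the kernel of $H^1(P;\R)\to H^1(\partial P;\R)$ has dimension at least two.
\end{enumerate}
These conditions persist in finite covers, and they hold in some finite cover. For (3) this follows from the largeness of $\pi_1(P)$ and from (D); see \cite[Sections~2 and~3]{BF19} and \cite{AFW15}. Until the end of Section~\ref{sec:det} we fix a prepared pair $(N,\phi)$ and write $C=C_\phi$. The JSJ-tori of a finite cover of $N$ are then the preimages of those of $N$.

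\begin{proposition}\label{prop:graph}
There is a finite directed graph $D\subset N$, with one component $D_P$ in the interior of each piece $P$, that has the following properties.
\begin{enumerate}
\item Each $D_P$ is strongly connected. It is a circle if $P$ is Seifert fibered, and $\pi_1(D_P)\to\pi_1(P)$ is onto if $P$ is hyperbolic.
\item Let $N'$ be a finite cover and let $D'$ be the preimage of $D$. A class in $H^1(N';\R)$ lies in the fibered cone of $\phi$ if and only if it is positive on all directed cycles of $D'$. It lies in $C$ if and only if it is non-negative on them.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P$ be hyperbolic. Choose a fibration in the fibered cone of $\phi|_P$ and a Markov partition for its pseudo-Anosov monodromy. Let $D_P$ be the transition graph, embedded along the suspension flow. Up to free homotopy and positive multiples, its directed cycles are the closed orbits of the flow. By Fried \cite{Fr79,Fr82}, the closure of the fibered cone consists of the classes that are non-negative on all closed orbits; see \cite[Theorem~A.7]{La19} for manifolds with boundary. Markov partitions lift, so the same holds in each finite cover of $P$. The lifted flow is transitive, so the preimage of $D_P$ is always strongly connected. Thus $\pi_1(D_P)$ has dense image in $\pi_1(P)$, and it surjects by (D).

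A class on $P=S^1\times\Sigma$ is fibered if and only if it is non-zero on the $S^1$-factor. We let $D_P$ be such a circle, directed so that $\phi$ is positive on it.

A class on $N'$ is now positive on all directed cycles if and only if its restriction to each piece lies in the same fibered cone as that of $\phi$. By (B) these classes form a convex set of fibered classes. By (B) and connectedness this set contains the fibered cone of $\phi$. Hence the two sets agree, and so do their closures.
\end{proof}

Recall that a class on a finite directed graph which is non-negative on all directed cycles has a non-negative representative cochain, which can be taken integral if the class is. One obtains it by correcting any representative with a shortest-path potential.

We conclude the section with some notation. Let $\what{N}=\varprojlim N'$. The group $\what{G}$ acts freely on $\what{N}$, with $\ol{G'}\backslash\what{N}=N'$. The universal cover $\wti{N}$ is a subset of $\what{N}$ that meets each $\what{G}$-orbit in a $G$-orbit. Let $\what{D}\subset\what{N}$ be the preimage of $D$. For a subgraph $X\subset\what{D}$ and $r\in\N$, let $B_r(X)$ be the union of $X$ and all undirected edge paths of length at most $r$ that start in $X$.

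For each piece $P$ we fix a lift $\wti{P}\subset\wti{N}$, with stabilizer $\G_P$. A directed cycle $c$ of $D_P$ will always come with a bi-infinite lift $\wti{c}\subset\wti{P}$. We also write $c$ for the element of $\G_P$ that shifts $\wti{c}$ by one period. The cycle is \emph{loxodromic} if $P$ is hyperbolic and this element is loxodromic. A \emph{line of type $c$} is a path $\ell=z\wti{c}$ with $z\in\what{G}$. Its closure is $\ol{\ell}=z\ccyc{c}\wti{c}$, and
\begin{equation}\label{eq:nbhd}
B_r(\ol{\ell})=z\ccyc{c}\cdot F
\end{equation}
for a finite subgraph $F\subset\wti{P}$ depending only on $c$ and $r$. In particular this set is compact.

We give the algebraic dual $V^*$ the topology of pointwise convergence. The group $\what{G}$ acts continuously on $V^*$. For $g\in G$ we define $[g]\in V^*$ by $[g](\eta)=\eta(g^n)/n$, where $n>0$ is sufficiently divisible. Then $h[g]=[hgh^{-1}]$ for $h\in G$, and $g\mapsto[g]$ is additive on abelian subgroups. For a directed cycle $c$ and a line $\ell=z\wti{c}$ we put
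\[ \mu_c:=[c]/\phi(c)\qquad\text{and}\qquad\mu_\ell:=z\mu_c.\]
Thus, if $\eta\in H^1(N';\R)$ and $\ell$ covers the directed cycle $\gamma$ of $D'$, then $\mu_\ell(\eta)=\eta(\gamma)/\phi(\gamma)$.

%===================================================
\section{The separation of periodic orbits}\label{sec:sep}

This section is devoted to the following theorem. It is essential that $r$ depends neither on the lines nor on $U$.

\begin{theorem}\label{thm:sep}
For any loxodromic cycles $c_1,c_2$ there is an $r\in\N$ with the following property. Let $\ell_1,\ell_2$ be lines of types $c_1,c_2$, and let $U\subset\what{G}$ be an open normal subgroup. Then there is a class $\psi\in C$ such that $\mu_{\ell_1}(\psi)=\mu_{\ell_2}(\psi)=0$ and such that every line $\ell$ with $\mu_\ell(\psi)=0$ is contained in $U\cdot B_r(\ol{\ell_1}\cup\ol{\ell_2})$.
\end{theorem}

The class $\psi$ will be dual to a union of lifts of two fixed surfaces. To find these surfaces we perturb a fibered class inside the hyperbolic pieces, as in \cite[Section~3]{BF19}.

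\begin{lemma}\label{lem:surfaces}
There are maps $f_1,f_2\colon N\to\R/\Z$, transverse to $0$, such that the cooriented surfaces $R_i=f_i^{-1}(0)$ and their dual classes $\psi_i$ satisfy the following.
\begin{enumerate}
\item $R_i$ misses the vertices of $D$, and it crosses the edges only positively.
\item Every directed cycle of $D$ meets $R_1\cup R_2$.
\item On each hyperbolic piece, $\psi_i$ is non-zero and not fibered.
\item On each JSJ-torus, $f_i$ is affine and non-constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi_0$ be an integral class in the fibered cone of $\phi$. Let $P$ be a hyperbolic piece, and let $e$ be the linear form that agrees with $x_P$ on the fibered cone of $\phi|_P$. Since $(N,\phi)$ is prepared, there is a non-zero rational class $\eta_P$ on $P$ that vanishes on $\partial P$ and has $e(\eta_P)=0$. We extend it by zero to $N$. As $x_P$ is a norm, neither of $\pm\eta_P$ lies in the closure of the cone. So the $t$ for which $\phi_0|_P+t\eta_P$ lies in the cone form a bounded interval, with rational endpoints $t_{P,1}<t_{P,2}$. We put
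\[ \psi_i=n\Big(\phi_0+\sum_P t_{P,i}\,\eta_P\Big),\]
where $n>0$ is chosen to make both classes integral. These classes lie in $C$ and satisfy (3), and their sum is positive on all directed cycles. They agree with $n\phi_0$ on the JSJ-tori, so they are non-zero there.

Represent $\psi_i|_D$ by a non-negative integral cochain. Define $f_i$ on $D$ by sending the vertices to $\frac12$ and winding each edge monotonically as often as the cochain prescribes. Define $f_i$ on the JSJ-tori as an affine representative of $\psi_i$. By homotopy extension and transversality we can extend $f_i$ to a representative of $\psi_i$ with the required properties.
\end{proof}

For the next two lemmas we fix $i$ and write $f=f_i$ and $R=R_i$. Let $\what{R}\subset\what{N}$ be the preimage of $R$. A \emph{wall} is a connected component of $\what{R}$. Equivalently, it is a compatible choice of one component of the preimage of $R$ in each finite cover. The same construction, applied to $R$ cut along the JSJ-tori, defines \emph{patches}. Applied to the pieces of $N$, it defines \emph{blocks}. Each patch lies in one wall and in one block.

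A component $A$ of the preimage of $R$ in $\wti{P}$ determines a patch, which we also call $A$. The stabilizer $K\subset\G_P$ of the component is finitely generated and lies in $\ker(\psi_i)$. The stabilizer of the patch in $\what{G}$ is $\ol{K}$.

Lift $f$ to $\wti{f}\colon\wti{N}\to\R$ and extend $\psi_i$ to $\what{G}\to\what{\Z}$. The \emph{height} of a point $zq\in\what{R}$, where $z\in\what{G}$ and $q\in\wti{N}$, is $\psi_i(z)+\wti{f}(q)\in\what{\Z}$. The height is well-defined and continuous, so it is constant on walls.

The next lemma is only needed for mixed manifolds. If $N$ is hyperbolic, then walls and patches are the same.

\begin{lemma}\label{lem:patches}
Let $A_1,A_2$ be patches in a common block whose stabilizers intersect trivially, and let $E_1,E_2$ be patches in a common block. If $A_j$ and $E_j$ lie in the same wall $W_j$ for $j=1,2$, then $A_1=E_1$ and $A_2=E_2$.
\end{lemma}

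\begin{proof}
Let $\Theta$ be a component of the preimage in $\what{N}$ of a JSJ-torus. We first show that distinct components of $\what{R}\cap\Theta$ have distinct heights, and that some non-trivial element of $\what{G}$ preserves all of them and the blocks adjacent to $\Theta$. After a translation, $\Theta$ is the closure of a plane in $\wti{N}$. Its stabilizer in $G$ has a basis $g,h$ with $\psi_i(g)=d>0$ and $\psi_i(h)=0$. Let $L_j$ be the straight line $\{\wti{f}=j\}$ in this plane. The components of $\what{R}\cap\Theta$ are the sets $g^\a\ol{L_j}$ with $\a\in\what{\Z}$ and $0\leq j<d$. Their heights $d\a+j$ are distinct, and $h$ is the required element.

Let $X$ be the inverse limit of the JSJ-graphs $X'$ of the finite covers $N'$. Its vertices are the blocks and its edges are the sets $\Theta$. A wall $W$ gives a connected surface in each $N'$. Let $Y'$ be the graph dual to the decomposition of this surface along the JSJ-tori, and let $Y=\varprojlim Y'$. The vertices of $Y$ are the patches in $W$. By the first paragraph, $Y\to X$ is injective on edges.

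By chains on $X$ or $Y$ we mean inverse limits of cellular $\F_2$-chains. These are the linear forms on the locally constant $\F_2$-valued functions. Such functions extend from closed subsets of a profinite set, so $Y\to X$ is injective on 1-chains. Furthermore $X$ has no non-zero 1-cycles. Indeed, the mod 2 homology cover of $X'$ is the JSJ-graph of a further cover, and it induces the zero map on $H_1(-;\F_2)$.

Let $A,E$ be patches in $W$. As each $Y'$ is finite and connected, there is a 1-chain $\zeta$ on $Y$ with $\partial\zeta=A-E$. Its image in $X$ is the unique 1-chain whose boundary is the difference of the blocks of $A$ and $E$. If these blocks agree, then $\zeta=0$ and $A=E$. Thus a wall has at most one patch in each block.

It remains to exclude that the block of $A_1,A_2$ differs from the block of $E_1,E_2$. In that case $W_1$ and $W_2$ give the same 1-chain on $X$. In each sufficiently large finite cover this chain involves an edge adjacent to the image of the first block. The corresponding torus meets the images of both walls. By compactness, some $\Theta$ adjacent to the first block meets both $W_1$ and $W_2$. The element $h$ associated to $\Theta$ preserves these walls and the block. Hence it preserves $A_1$ and $A_2$, contrary to the hypothesis.
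\end{proof}

\begin{lemma}\label{lem:close}
For each loxodromic cycle $c$ there is a $k\in\N$ such that for every $m\in\N$ there is an $r\in\N$ with the following property. Let $\ell$ be a line of type $c$, and let $p$ be a directed path of length $m$ in $\what{D}$. If more than $k$ points of $p\cap\what{R}$ lie on walls that meet $\ol{\ell}$, then $p\subset B_r(\ol{\ell})$.
\end{lemma}

\begin{proof}
We may assume that $\ell=\wti{c}\subset\wti{P}$. We may also assume that $n:=\psi_i(c)$ is positive, since otherwise no wall meets $\ol{\ell}$. For each $j\in\Z$ the path $\wti{c}$ meets $\{\wti{f}=j\}$ exactly once. Let $A_j$ be the component of the preimage of $R$ in $\wti{P}$ through this point, and let $K_j\subset\G_P$ be its stabilizer. Then $cA_j=A_{j+n}$.

By (C), the group $K_j$ is geometrically finite. If its limit set contained a fixed point of $c$, then this point would be a conical limit point, and $K_j$ would contain a non-trivial power of $c$. This is impossible, because $\psi_i(c)>0$. So large powers of $c$ move the limit set of $K_j$ into arbitrarily small neighborhoods of the attracting point of $c$. It follows that there is a $k$ such that $K_j$ and $K_{j+d}$ have disjoint limit sets for all $j$ and all $d\geq k$. For such $d$ we have $K_j\cap K_{j+d}=1$, and by (D) also $\ol{K_j}\cap\ol{K_{j+d}}=1$.

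Write $p=z\wti{p}$, where $z\in\what{G}$ and $\wti{p}$ belongs to a fixed finite list of paths in the chosen lifts of the pieces. The heights of successive points of $p\cap\what{R}$ increase by one. Hence $\wti{p}$ meets patches $E,E'$, whose heights differ by an integer $d\geq k$, such that $zE$ and $zE'$ lie in the same walls as certain patches $c^\a A_j$ and $c^{\a'}A_{j'}$. Comparing heights gives
\[ n(\a'-\a)+j'-j=d,\]
so $\a'-\a\in\Z$ by (E). We can therefore arrange that $\a'=\a$, $0\leq j<n$ and $j'=j+d$. Since $c^\a$ preserves $\ol{\ell}$, we can replace $p$ by $c^{-\a}p$ and assume that $\a=0$.

Lemma~\ref{lem:patches} now gives $zE=A_j$ and $zE'=A_{j+d}$. In particular $\wti{p}\subset\wti{P}$, and there are $g,g'\in\G_P$ with $gE=A_j$ and $g'E'=A_{j+d}$. Then
\[ z\in\ol{K_j}\,g\cap\ol{K_{j+d}}\,g'.\]
By (D), the element $z$ lies in $\G_P$ and is determined by $E$, $E'$ and $j$. This leaves finitely many possibilities for $p$, all in $\wti{P}$. The preimage of $D_P$ in $\wti{P}$ is connected, so all of them lie in $B_r(\wti{c})$ for some $r$.
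\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Choose a $k$ as in Lemma~\ref{lem:close} that works for both cycles and both surfaces. By Lemma~\ref{lem:surfaces}~(2) there is an $m$ such that each directed path of length $m$ in $\what{D}$ meets one of $\what{R}_1,\what{R}_2$ in more than $2k$ points. Choose $r$ accordingly, again for both cycles and both surfaces.

The set $O=U\cdot B_r(\ol{\ell_1}\cup\ol{\ell_2})$ is the preimage of a subgraph in a finite cover. So the directed paths of length $m$ that are not contained in $O$ form a compact set. By Lemma~\ref{lem:close}, each such path $p$ meets a wall of $R_1$ or $R_2$ that is disjoint from $\ol{\ell_1}\cup\ol{\ell_2}$. Disjoint compact subsets of $\what{N}$ have disjoint images in some finite cover $N'$. Thus the image of $p$ in $N'$ meets a component of the preimage of some $R_i$ which misses the images of $\ell_1$ and $\ell_2$. This condition is open in $p$ and persists in further covers. By compactness, one cover $N'$ works for all $p$.

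Let $\psi$ be the sum of the classes dual to all these components in $N'$. All their intersections with $D'$ are positive, so $\psi\in C$. By construction $\mu_{\ell_1}(\psi)=\mu_{\ell_2}(\psi)=0$, and $\mu_\ell(\psi)>0$ for each line $\ell$ not contained in $O$.
\end{proof}

%===================================================
\section{The detection of periodic orbits}\label{sec:det}

The following notions depend only on the triple $(V,C,\phi)$. In particular they are invariant under $\what{G}$.
\begin{enumerate}
\item A \emph{state} is a functional $\mu\in V^*$ with $\mu(C)\geq0$ and $\mu(\phi)=1$. The states form a convex set $\St$. It is compact, because for each $\eta\in V$ we have $t\phi\pm\eta\in C$ for large $t$.
\item For $\psi\in C$ we consider the face $\St(\psi)=\{\mu\in\St\mid\mu(\psi)=0\}$. We call $\psi$ \emph{thin} if the set of extreme points of $\St(\psi)$ is closed.
\item A state is \emph{special} if it is an extreme point of $\St(\psi)$ for some thin $\psi$.
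\item Two states are \emph{linked} if there is no thin class on which both vanish.
\end{enumerate}
We want to compare these notions with the geometry of $N$. A state is \emph{loxodromic} if it equals $z\mu_c$ for a loxodromic cycle $c$ and some $z\in\what{G}$. It is \emph{discrete} if moreover $z$ can be chosen in $G$. For each hyperbolic piece $P$ we fix a vertex of $D_P$ and a lift of it to $\wti{P}$. A \emph{loop} is a directed cycle based at this vertex, with the corresponding lift. The loops form a semigroup that generates $\G_P$.

\begin{theorem}\label{thm:det}
\leavevmode
\begin{enumerate}
\item Every loxodromic state is special. The remaining special states form finitely many $\what{G}$-orbits.
\item A set of special states lies in finitely many $\what{G}$-orbits if and only if it is covered by finitely many faces $\St(\psi)$ with $\psi$ thin.
\item If $a,b\in\G_P$ are non-commuting loops, then $z\mu_a$ and $z\mu_b$ are linked for all $z\in\what{G}$.
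\item Given two $\what{G}$-orbits of loxodromic states, the linked pairs in their product form finitely many $\what{G}$-orbits. Each of these contains a pair of discrete states.
\end{enumerate}
\end{theorem}

The proof rests on four lemmas.

\begin{lemma}\label{lem:states}
\leavevmode
\begin{enumerate}
\item Any two or three distinct loxodromic states are linearly independent.
\item Let $c,c'$ be loxodromic cycles and suppose that $z\mu_{c'}=\mu_c$. Then they lie in the same piece $P$, and $z\in\ccyc{c}g$ for some $g\in\G_P$ that maps the axis of $c'$ to the axis of $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_j=z_j\wti{c}_j$, $j=1,2$, be lines of loxodromic type, and let $\ell=z\wti{c}'$ be a line whose state lies in the span of $\mu_{\ell_1}$ and $\mu_{\ell_2}$. Applying Theorem~\ref{thm:sep} for all $U$, we see that $\ell$ lies in the compact set $B_r(\ol{\ell_1}\cup\ol{\ell_2})$. Let $v$ be a vertex of $\wti{c}'$. By \eqref{eq:nbhd}, two of the vertices $z(c')^iv$, $i\in\Z$, lie in the same set $z_j\ccyc{c_j}w$, where $w$ is a vertex in the lift $\wti{P}$ containing $\wti{c}_j$. As $\what{G}$ acts freely, there are $g\in\G_P$, $n>0$ and $\a,\b\in\what{\Z}$ with
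\[ z=z_jc_j^\a g\qquad\text{and}\qquad z(c')^n=z_jc_j^\b g.\]
Hence $g(c')^ng^{-1}=c_j^{\b-\a}$, and $\b-\a\in\Z$ by (E). So $g\mu_{c'}=\mu_{c_j}$ and $\mu_\ell=\mu_{\ell_j}$. This proves (1). Taking $\ell_1=\ell_2=\wti{c}$ proves (2).
\end{proof}

We record three consequences of (2). Discrete states in the same $\what{G}$-orbit lie in the same $G$-orbit. The stabilizer of $\mu_c$ in $\what{G}$ is the closure of the maximal cyclic subgroup of $\G_P$ containing $c$. Finally, if $b\in\G_P$ does not commute with $c$, then $b$ fixes $[b]$ but not $[c]$, so $[c]$ is not a multiple of $[b]$.

\begin{lemma}\label{lem:hull}
For $\psi\in C$, the face $\St(\psi)$ is the closed convex hull of the states $\mu_\ell$ of the lines with $\mu_\ell(\psi)=0$.
\end{lemma}

\begin{proof}
Suppose that $\mu\in\St(\psi)$ lies outside the hull. We separate it from the hull by an element of $V$ and subtract a multiple of $\phi$. This gives $\eta\in V$ with $\mu(\eta)<0$ and with $\mu_\ell(\eta)>0$ for all the lines in question. Let $\eta$ and $\psi$ be defined on $N'$. On each of the finitely many embedded directed cycles of $D'$, either $\psi>0$, or $\psi=0$ and $\eta>0$. So $\eta+n\psi\in C$ for large $n$. This gives the contradiction $\mu(\eta)\geq0$.
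\end{proof}

For $\psi\in C\cap H^1(N';\R)$ let $Z(\psi)\subset D'$ be the union of the directed cycles on which $\psi$ vanishes. Its components are strongly connected. A non-negative cochain representing $\psi$ vanishes on $Z(\psi)$. So a line projects into $Z(\psi)$ if and only if its state vanishes on $\psi$. We call $Z(\psi)$ \emph{abelian} if the fundamental group of each component has abelian image in $\pi_1(N')$.

\begin{lemma}\label{lem:tubes}
Let $\ell_1,\ell_2$ and $r$ be as in Theorem~\ref{thm:sep}. If $\ell_1=\ell_2$, or if $B_r(\ol{\ell_1})$ and $B_r(\ol{\ell_2})$ are disjoint, then there is a $\psi\in C$ with $\mu_{\ell_1}(\psi)=\mu_{\ell_2}(\psi)=0$ and with $Z(\psi)$ abelian. Furthermore, each loxodromic state is an extreme point of $\St$.
\end{lemma}

\begin{proof}
Let $c=c_j$ and $B=B_r(\wti{c})$. The elements $g\in G$ with $gB\cap B\neq\emptyset$ form finitely many double cosets of $\cyc{c}$, and $\ccyc{c}\cap G=\cyc{c}$ by (E). So in every sufficiently small finite-index normal subgroup $G'$, all such elements lie in $\cyc{c}$. The image of $B$ in $N'$ is then $(G'\cap\cyc{c})\backslash B$, and its fundamental group has cyclic image in $G'$. The image $B_j'\subset N'$ of $B_r(\ol{\ell_j})$ is a translate of this graph, so it has the same property. In the second case of the lemma we also take $G'$ so small that $B_1'\cap B_2'=\emptyset$.

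Apply Theorem~\ref{thm:sep} with $U=\ol{G'}$, and regard the resulting $\psi$ as a class on a cover of $N'$. Each component of $Z(\psi)$ projects into $B_1'$ or $B_2'$, so $Z(\psi)$ is abelian.

Now let $\ell_1=\ell_2$. Every line whose state vanishes on $\psi$ projects into $B_1'$. So its state agrees with $\mu_{\ell_1}$ on $H^1(N';\R)$. By Lemma~\ref{lem:hull}, this holds for every state in the face $\St(\psi)$. If $\mu_{\ell_1}$ is the midpoint of two states, then both lie in this face. Since $G'$ can be arbitrarily small, both equal $\mu_{\ell_1}$.
\end{proof}

\begin{lemma}\label{lem:thin}
A class $\psi\in C\cap H^1(N';\R)$ is thin if and only if $Z(\psi)$ is abelian. In this case the extreme points of $\St(\psi)$ are states of lines, and they lie in finitely many $\what{G}$-orbits.
\end{lemma}

\begin{proof}
Suppose that $Z(\psi)$ is abelian. Let $\mathcal{K}$ be the set of states of the lines that cover embedded directed cycles of $Z(\psi)$. It is a finite union of $\ol{G'}$-orbits, so it is compact. Each directed cycle of $Z(\psi)$ is homologous, within its component, to a sum of embedded directed cycles. As $g\mapsto[g]$ is additive on abelian subgroups, the state of each line over $Z(\psi)$ is a convex combination of points of $\mathcal{K}$. By Lemma~\ref{lem:hull} and Milman's converse to the Krein--Milman theorem, the extreme points of $\St(\psi)$ lie in $\mathcal{K}$. They form a $\ol{G'}$-invariant set, hence a finite union of compact orbits. So $\psi$ is thin.

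Suppose that $Z(\psi)$ is not abelian. Then at some vertex it has two directed cycles that represent non-commuting elements $a,b$ of a conjugate of the group of a hyperbolic piece. After replacing $a$ by $a^nb^n$ we may assume that $a$ is loxodromic. Then $[a]/\phi(a)$ and $[b]/\phi(b)$ are distinct points of $\St(\psi)$. By Lemma~\ref{lem:tubes}, the states $[a^nb^n]/\phi(a^nb^n)$ are extreme points of $\St(\psi)$ for large $n$. For each $\eta\in V$ and all sufficiently divisible $n$ we have
\[ [a^nb^n](\eta)=\eta(a^n)+\eta(b^n)=n([a]+[b])(\eta).\]
So along $n=1!,2!,3!,\dots$ these extreme points converge to $([a]+[b])/\phi(ab)$, which is not extreme. Thus $\psi$ is not thin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
(1) Loxodromic states are special by Lemmas~\ref{lem:tubes} and~\ref{lem:thin}. Any other special state is the state of a line whose type is parabolic or lies in a Seifert fibered piece. Each Seifert fibered piece contributes at most one orbit. In the parabolic case the state is a translate of $[g]/\phi(g)$, where $g$ lies in one of finitely many peripheral subgroups $\Z^2$ of the pieces. For a given subgroup these functionals lie on an affine line, so at most two of them are extreme in $\St$.

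(2) One implication follows from Lemma~\ref{lem:thin}. The other holds because each thin class has a finite $\what{G}$-orbit.

(3) We may assume that $z=1$. If $\mu_a$ and $\mu_b$ vanish on $\psi\in C$, then one component of $Z(\psi)$ carries positive powers of $a$ and $b$. These do not commute, so $\psi$ is not thin.

(4) Let $\ell_j=z_j\wti{c}_j$ be lines of given loxodromic types whose states are linked. By Lemmas~\ref{lem:tubes} and~\ref{lem:thin}, the graphs $B_r(\ol{\ell_1})$ and $B_r(\ol{\ell_2})$ share a vertex. By \eqref{eq:nbhd} this gives $z_2c_2^\b=z_1c_1^\a g$, where $g$ lies in a finite subset of $G$ that depends only on $c_1$ and $c_2$. The pair of states is then the translate of $(\mu_{c_1},g\mu_{c_2})$ by $z_1c_1^\a$.
\end{proof}

%===================================================
\section{The construction of the commensuration}\label{sec:comm}

In this section we prove the following theorem, which is the main step towards Theorems~\ref{mainthm} and~\ref{mainthm2}.

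\begin{theorem}\label{thm:comm}
Suppose that neither $M$ nor $N$ is a graph manifold. Let $T\colon V(M)\to V(N)$ be a linear isomorphism that maps a virtual fibered cone $C_\phi$ onto a virtual fibered cone. Then each hyperbolic piece of $M$ is commensurable to a hyperbolic piece of $N$. If $M$ and $N$ are hyperbolic, then $T$ is a multiple of a geometric map.
\end{theorem}

For each $\eta\in V(N)$ we have $T\phi+t\eta\in T(C_\phi)$ for small $|t|$. So $T\phi$ is fibered and $T(C_\phi)=C_{T\phi}$. The conclusions descend from finite covers, so we may assume that $(M,\phi)$ and $(N,T\phi)$ are prepared. We write $G=\pi_1(M)$ and $H=\pi_1(N)$, and we put $\tau(\mu)=\mu\circ T^{-1}$.

The linear map $\tau$ restricts to a homeomorphism between the two spaces of states. Both $\tau$ and $\tau^{-1}$ preserve special states and linked pairs. By Theorem~\ref{thm:det}~(2), they map each orbit of special states into finitely many orbits.

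We fix a hyperbolic piece of $M$, with group $\G\subset G$. From now on all loops are in $\G$. A loop $s$ is \emph{good} if it is loxodromic and $\tau(z\mu_s)$ is loxodromic for all $z\in\what{G}$. A loop conjugate to a good loop is good.

\begin{lemma}\label{lem:good}
Let $s$ be a loop. Every finite-index subgroup of $\G$ contains a loop $a$ such that the loops $sa^n$, for large $n$, are good and pairwise non-commuting.
\end{lemma}

\begin{proof}
Choose a loop $t$ that does not commute with $s$. For large $m$ the loop $s^mt^m$ is loxodromic and does not commute with $s$. Let $a$ be a positive power of it in the given subgroup, with attracting and repelling points $a^+$ and $a^-$. No two of the elements $sa^n$ commute.

We have $s(a^+)\neq a^-$. Otherwise $sas^{-1}$ and $a^{-1}$ would have a common positive power, although $\phi(a)>0$. Hence $sa^n$ is loxodromic for large $n$, and the axes converge to the geodesic from $a^-$ to $s(a^+)$. These axes are distinct, and the $\G$-translates of a given axis form a locally finite family. By Lemma~\ref{lem:states}~(2), each $\what{G}$-orbit therefore contains $\mu_{sa^n}$ for only finitely many $n$. By Theorem~\ref{thm:det}~(1) and~(2), the special states whose image under $\tau$ is not loxodromic lie in finitely many $\what{G}$-orbits. The lemma follows.
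\end{proof}

The next lemma lets us pass from $\what{H}$ to $H$.

\begin{lemma}\label{lem:polygon}
Let $c_1,h_1,\dots,c_k,h_k\in H$, and let $\a\in\what{\Z}^k$ be a solution of
\[ c_1^{\a_1}h_1\cdots c_k^{\a_k}h_k=1.\]
Put $p_j=c_1^{\a_1}h_1\cdots c_{j-1}^{\a_{j-1}}h_{j-1}$. If $p_1[c_1],\dots,p_k[c_k]$ are linearly independent, then $\a$ lies in $\Z^k$ and is isolated in the set of solutions.
\end{lemma}

\begin{proof}
Choose a normal subgroup $H'\subset H$ of finite index $n$ such that the functionals are independent on $\Hom(H',\R)$. Choose $m\in\Z^k$ with $\a\equiv m \bmod n$, and put
\[ q_j=c_1^{m_1}h_1\cdots c_{j-1}^{m_{j-1}}h_{j-1}\qquad\text{and}\qquad u_j=q_jc_j^nq_j^{-1}\in H'.\]
Since $q_j\equiv p_j$ modulo $\ol{H'}$, the $u_j$ have linearly independent images in $L=H_1(H';\Z)/\text{torsion}$. For exponents of the form $m+n\b$ the equation reads
\[ u_1^{\b_1}\cdots u_k^{\b_k}=q_{k+1}^{-1}.\]
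It has a solution, so $q_{k+1}\in\ol{H'}\cap H=H'$. In $L\otimes\what{\Z}$ it becomes a linear system of rank $k$ for $\b$, with integral coefficients and integral right-hand side. By (E) such a system has at most one solution, and this solution is integral.
\end{proof}

We say that a continuous map $\sigma\colon\what{G}\to\what{H}$ \emph{tracks} a state $\mu$ of $M$ if
\[ z\mapsto\sigma(z)^{-1}\tau(z\mu)\]
is locally constant and its values are discrete states of $N$. Two continuous maps $\sigma,\sigma'$ are \emph{equivalent} if $z\mapsto\sigma(z)^{-1}\sigma'(z)$ is locally constant with values in $H$. Equivalent maps track the same states. Recall that each discrete state $\nu$ of $N$ is a multiple of $[c]$ for some $c\in H$ such that $\ccyc{c}$ is the stabilizer of $\nu$.

\begin{lemma}\label{lem:track}
Let $k\in\{2,3\}$, and let $\mu_j$, $j\in\Z/k$, be the states of pairwise non-commuting good loops.
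\begin{enumerate}
\item For each $j$ there is a map $\sigma_j$ that tracks $\mu_{j-1}$ and $\mu_j$.
\item Any such maps $\sigma_1,\dots,\sigma_k$ are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:states} the $\mu_j$ are distinct and linearly independent. So for each $z$ the states $\tau(z\mu_j)$ are linearly independent.

(1) By Theorem~\ref{thm:det}, the pairs $(\tau(z\mu_{j-1}),\tau(z\mu_j))$ lie in finitely many $\what{H}$-orbits. In each of these we can fix a pair $(\nu,\nu')$ of discrete states. Let their stabilizers be $\ccyc{c}$ and $\ccyc{c'}$. If $c^\a=(c')^\b$, then $\a,\b\in\Z$ by Lemma~\ref{lem:polygon}. Then $\a[c]=\b[c']$, so $\a=\b=0$. The orbits are therefore free, and they are compact and disjoint. Hence there is a unique continuous map $\sigma_j$ such that $\sigma_j(z)^{-1}$ moves the pair associated to $z$ to one of the fixed pairs.

(2) Near a given point of $\what{G}$ we have
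\[ \tau(z\mu_j)=\sigma_j(z)\nu_j=\sigma_{j+1}(z)\nu_j'\]
with constant discrete states $\nu_j,\nu_j'$. These lie in the same $\what{H}$-orbit, so $\nu_j=h_j\nu_j'$ for some $h_j\in H$. Let $\ccyc{c_j}$ be the stabilizer of $\nu_j$. Then
\[ \sigma_j(z)^{-1}\sigma_{j+1}(z)=c_j^{\a_j(z)}h_j,\]
and $\a_j$ is continuous by (E). The product of these $k$ elements is $1$. In the notation of Lemma~\ref{lem:polygon} we have $p_j=\sigma_1(z)^{-1}\sigma_j(z)$. So $p_j[c_j]$ is a non-zero multiple of $\sigma_1(z)^{-1}\tau(z\mu_j)$, and these functionals are independent. By Lemma~\ref{lem:polygon}, the $\a_j$ are integral and locally constant.
\end{proof}

\begin{lemma}\label{lem:cocycle}
Let $a,b$ be non-commuting good loops, and let $\sigma$ track $\mu_a$ and $\mu_b$.
\begin{enumerate}
\item The map $\sigma$ tracks $\mu_s$ for every good loop $s$.
\item For each $\gamma\in\G$, the map $\sigma_\gamma(z):=\sigma(z\gamma)$ is equivalent to $\sigma$.
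\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $s$ commutes with $a$ or $b$, then $\mu_s$ equals $\mu_a$ or $\mu_b$. Otherwise apply Lemma~\ref{lem:track} to $a,b,s$.

(2) The elements $\gamma$ with this property form a subgroup, so it suffices to treat a loop $s$. By Lemma~\ref{lem:good} there are loops $t_1,t_2$ such that $st_1$ and $st_2$ are good and do not commute. The conjugate loops $t_js$ are also good. By (1), the map $\sigma$ tracks $\mu_{t_js}$, and so $\sigma_s$ tracks $s\mu_{t_js}=\mu_{st_j}$. Thus $\sigma$ and $\sigma_s$ both track $\mu_{st_1}$ and $\mu_{st_2}$. They are equivalent by Lemma~\ref{lem:track} with $k=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
By Lemmas~\ref{lem:good} and~\ref{lem:track} there exist $a,b,\sigma$ as in Lemma~\ref{lem:cocycle}. For $\gamma\in\G$ the function $\kappa(z,\gamma)=\sigma(z)^{-1}\sigma(z\gamma)$ takes values in $H$ and is locally constant in $z$. It satisfies
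\[ \kappa(z,\gamma\delta)=\kappa(z,\gamma)\,\kappa(z\gamma,\delta).\]
Choose an open normal subgroup $U\subset\what{G}$ such that $\kappa(z,\gamma)$ depends only on the coset $Uz$, for all $\gamma$ in a finite symmetric generating set. By the displayed identity this then holds for all $\gamma\in\G$. So $\theta(\gamma):=\kappa(1,\gamma)$ defines a homomorphism from $\G':=\G\cap U$ to $H$.

After shrinking $U$, the functions $\sigma(z)^{-1}\tau(z\mu_a)$ and $\sigma(z)^{-1}\tau(z\mu_b)$ are constant on $U$. An element of $\ker(\theta)$ then fixes $\mu_a$ and $\mu_b$. It therefore commutes with $a$ and $b$, and is trivial. Thus $\theta$ is injective.

A hyperbolic 3-manifold group does not split over an abelian subgroup. So $\theta(\G')$ fixes a vertex of the Bass--Serre tree of the JSJ-decomposition of $N$. It has trivial center and is not free, so it does not embed in the group of a Seifert fibered piece. Hence it is conjugate into the group of a hyperbolic piece. It has finite index there, because a Kleinian group isomorphic to a lattice is a lattice. Together with Mostow--Prasad rigidity this proves the first assertion.

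Now let $M$ and $N$ be hyperbolic. Put $y=\sigma(1)$ and $Q=T^{-1}\circ y\circ\theta_*$. We must show that $Q$ is a scalar.

Let $s$ be a good loop. By Lemma~\ref{lem:cocycle}~(1) the state $\nu=y^{-1}\tau(\mu_s)$ is discrete. For sufficiently divisible $n$, the element $s^n$ lies in $\G'$ and is so close to $1$ that
\[ \nu=\sigma(s^n)^{-1}\tau(s^n\mu_s)=\theta(s^n)^{-1}\nu.\]
So $\theta(s^n)$ is a non-trivial element of $H$ in the stabilizer of $\nu$. By (E), it follows that $\nu$ is a multiple of $[\theta(s^n)]$. Consequently $\mu_s\circ Q=\nu\circ\theta_*$ is a multiple of $\mu_s$. For all $\eta\in V(M)$ and all good loops $s$ we obtain
\begin{equation}\label{eq:quadratic}
[s](Q\eta)\cdot[s](\phi)=[s](\eta)\cdot[s](Q\phi).
\end{equation}

Fix $\eta$ and a finite-index subgroup $\G''$ on which $\eta$, $Q\eta$ and $Q\phi$ are defined. Consider the quadratic polynomial $q=(Q\eta)\cdot\phi-\eta\cdot(Q\phi)$ on $H_1(\G'';\R)$. For any loop $s\in\G''$, Lemma~\ref{lem:good} and \eqref{eq:quadratic} give a loop $t\in\G''$ with $q(s+nt)=0$ for all large $n$. Hence $q(s)=0$. The loops in $\G''$ generate $\G''$, since the corresponding cover of the graph is strongly connected. Their classes thus form a semigroup that spans $H_1(\G'';\R)$, and so $q=0$.

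Take $\eta$ not proportional to $\phi$. Unique factorization of polynomials gives $Q\phi=\lambda\phi$ for some $\lambda\in\R$. For arbitrary $\eta$, the identity $q=0$ now gives $Q\eta=\lambda\eta$.
\end{proof}

%===================================================
\section{The proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Lemma~\ref{lem:smooth}, (1) implies (2). By the same lemma and the existence of fibered classes, (2) implies (3). By Theorem~\ref{thm:comm}, (3) implies (4). Finally, deck transformations preserve the Thurston norm, and by Mostow--Prasad rigidity each $\theta$ is induced by a homeomorphism of finite covers. So (4) implies (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
We saw in the introduction that commensurable manifolds have isometric spaces. Conversely, if $V(N)$ is isometric to $V(M)$, then the Thurston seminorm of every finite cover of $N$ is a norm. So $N$ is hyperbolic by \cite[Proposition~1.1]{BF19}, and Theorem~\ref{mainthm} applies.
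\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
Let $T\colon V(M)\to V(N)$ be an isometry. There is nothing to prove if both manifolds are graph manifolds. If neither is, then we apply Lemma~\ref{lem:smooth} and Theorem~\ref{thm:comm} to $T$ and $T^{-1}$. It remains to exclude that $N$ is a graph manifold while $M$ is not.

Let $\phi\in V(M)$ be fibered and put $\phi'=T\phi$. After passing to finite covers, $(M,\phi)$ is prepared and $\phi'$ is defined on $N$. Since $\|\phi'\|>0$, we may also assume that all pieces of $N$ are products $S^1\times\Sigma$ with $\chi(\Sigma)<0$; in the other cases the virtual seminorm vanishes. For each finite cover $N'$, with pieces $S^1\times\Sigma_v$ and $S^1$-factors $f_v$, we then have
\[ x_{N'}(\eta)=\sum_v|\chi(\Sigma_v)|\cdot|\eta(f_v)|;\]
see \cite[Section~2]{BF19}. The class $\phi'$ inherits the differentiability property of Lemma~\ref{lem:smooth}. So each summand that vanishes at $\phi'$ vanishes identically.

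Let $D\subset N$ be the union of those $S^1$-factors on which $\phi'$ is non-zero, directed so that $\phi'$ is positive. The cone
\[ T(C_\phi)=\{\eta\mid\|\phi'+\eta\|=\|\phi'\|+\|\eta\|\}\]
consists of the classes that are non-negative on all components of the preimages of $D$. Lemma~\ref{lem:hull} and the first half of the proof of Lemma~\ref{lem:thin} use only such a description of the cone. As $D$ is a disjoint union of circles, they show that $0$ is thin in $T(C_\phi)$. But $M$ has a hyperbolic piece, so by Lemma~\ref{lem:thin} the class $0$ is not thin in $C_\phi$. This is a contradiction.
\end{proof}

We finish with the equivariant case that was mentioned in the introduction.

\begin{corollary}[Xu \cite{Xu26}]\label{cor:xu}
Let $G$ and $H$ be the fundamental groups of hyperbolic $3$-manifolds $M$ and $N$. Up to an inner automorphism, each isomorphism $\Phi\colon\what{G}\to\what{H}$ of profinite groups maps $G$ onto $H$.
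\end{corollary}

\begin{proof}
Consider finite covers that correspond under $\Phi$. By \cite[Theorems~1.2 and~1.3]{Li23}, the map induced by $\Phi$ on their completed first homology modulo torsion has the form $uF$. Here $u\in\what{\Z}^\times$, and $F$ is an integral isomorphism whose dual preserves the Thurston norm. For nested covers with $b_1>0$, naturality gives a relation $mu=m'u'$ between the two units, with non-zero integers $m,m'$. Hence $u=\pm u'$, and we can use the same $u$ for all covers. The maps $F$ then define a $\Phi$-equivariant isometry $T\colon V(M)\to V(N)$.

We apply Section~\ref{sec:comm} to prepared regular covers that correspond under $\Phi$, with groups $G_0$ and $H_0$. By equivariance, $z\mapsto\Phi(z)y$ tracks $\mu_a$ and $\mu_b$, where $y=\sigma(1)$. After conjugating $\Phi$ by $y^{-1}$, Lemma~\ref{lem:cocycle}~(2) gives $\Phi(G_0)\subset H_0$. Equality holds by (D).

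For $g\in G$ write $\Phi(g)=hz$ with $h\in H$ and $z\in\what{H}_0$. Then $z$ normalizes $H_0$. Let $c_1,c_2\in H_0$ be non-commuting loxodromic loops. As $H_0$ is conjugacy separable \cite{HWZ13}, there are $h_j\in H_0$ such that $zh_j^{-1}$ centralizes $h_jc_jh_j^{-1}$. Evaluating on integral classes, we see that $zh_j^{-1}$ fixes $h_j\mu_{c_j}$. By Lemma~\ref{lem:states}, it lies in the closure of a maximal cyclic subgroup $K_j$ containing $h_jc_jh_j^{-1}=zc_jz^{-1}$. We have $K_1\cap K_2=1$, so $z\in H_0$ by (D). Thus $\Phi(G)\subset H$, and equality again follows from (D).
\end{proof}

\end{document}
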